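\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Isotopy stability under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a noncollapsing sequence of Riemannian manifolds with sectional
curvature bounded below can be deformed, with an arbitrarily small loss in the
bound, until it is isometric to its limit over any given compact part of the
smooth locus. If the limit is a closed manifold of curvature $>\kappa$, the
deformation can be made through metrics of curvature $>\kappa$. The space of
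positively curved metrics on a closed manifold is shown to have the same weak
homotopy type in the $C^0$ and $C^\infty$ topologies. We also apply these
results to the smoothing problem for Alexandrov spaces with isolated
singularities.
\end{abstract}

\maketitle

\section{Introduction}

Stability theorems describe what is shared by the members of a noncollapsing
sequence with a lower curvature bound. Perelman \cite{Per1}, \cite{Kap2} proved
that they are eventually homeomorphic to the limit, and Yamaguchi \cite{Ya}
obtained diffeomorphisms when the limit is a Riemannian manifold. Mitsuishi and
Yamaguchi \cite{MY} lifted strictly concave functions from the limit to obtain
good coverings with isomorphic nerves. Recently Lebedeva \cite{Le} proved
bi-Lipschitz stability, and Ge, Qian and Tuschmann \cite{GQT} proved PL
stability. Differentiable stability fails for singular limits in dimensions at
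least seven \cite{GQTT}.

These theorems identify the underlying spaces. They do not say whether the
metrics can be deformed into each other while the curvature bound is kept,
even if the limit is smooth. The difficulty is that the sequence has no upper
curvature bound. For scalar curvature, $C^0$-close metrics can be compared by
the Ricci flow \cite{Ba}, \cite{Bu}, but that flow does not in general preserve
positive sectional curvature \cite{BK}. In this paper we construct the
deformations in all dimensions by means of concave functions.

Throughout, $n\ge2$. An open subset of an Alexandrov space is called
\emph{Riemannian} if it is a smooth manifold without boundary on which the
distance is locally induced by a smooth metric tensor. We realize each
convergent sequence and its limit in a common metric space. Our main results
are the following.

\begin{theorem}\label{thm:local}
Let $(M_i,g_i)$ be complete Riemannian $n$-manifolds with $\sec\ge\kappa-o(1)$
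converging to an $n$-dimensional space $X$ in the pointed Gromov--Hausdorff
topology. Let $(N,h)$ be a Riemannian open subset of $X$, and let
$K\subset V\Subset N$ with $K$ compact and $V$ open. Then for large $i$ there
are open sets $V_i\subset M_i$, diffeomorphisms $f_i:V_i\to V$ moving points by
$o(1)$, and smooth paths of metrics $g_{i,t}$ on $M_i$, $0\le t\le1$, such that,
uniformly in $t$,
\begin{enumerate}
\item $g_{i,0}=g_i$, $|g_{i,t}-g_i|_{g_i}=o(1)$, and $g_{i,t}=g_i$ outside a
compact subset of $V_i$;
\item $\sec g_{i,t}\ge\kappa-o(1)$;
\item $g_{i,1}=f_i^*h$ on a neighborhood of $f_i^{-1}(K)$.
\end{enumerate}
\end{theorem}

For a smooth limit, a strict bound is kept without any loss.

\begin{theorem}\label{thm:isotopy}
For every closed Riemannian $n$-manifold $(N,h)$ with $\sec>\kappa$ there is
$\delta>0$ with the following property. If a closed Riemannian $n$-manifold
$(M,g)$ satisfies $\sec\ge\kappa$ and $d_{GH}(M,N)<\delta$, then there are a
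diffeomorphism $f:M\to N$ and a smooth path $G_t$ from $g$ to $f^*h$ with
$\sec G_t>\kappa$ for $0<t\le1$.
\end{theorem}

Thus the moduli space of metrics with $\sec>\kappa$ on a closed manifold has the
same components in the Gromov--Hausdorff topology as in the smooth one. The
construction works in families. Let $\mathcal R_\kappa(N)$ be the set of smooth
metrics on $N$ with $\sec>\kappa$.

\begin{theorem}\label{thm:whe}
For every closed manifold $N$ and every $\kappa\in\R$, the identity map
$(\mathcal R_\kappa(N),C^\infty)\to(\mathcal R_\kappa(N),C^0)$ is a weak homotopy
equivalence.
\end{theorem}

An $n$-dimensional Alexandrov space is \emph{smoothable} if it is a pointed
limit of complete Riemannian $n$-manifolds with some common lower curvature
bound. See \cite{Kap1}, \cite{Pet2} for the problem of recognizing such spaces.
Theorem \ref{thm:local} allows us to cut and paste smoothings. For isolated
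singularities, the problem turns out to be local and independent of the
curvature bound.

\begin{theorem}\label{thm:smoothing}
Let $X$ be a compact $n$-dimensional Alexandrov space with curvature $\ge\kappa$
which is Riemannian outside a finite set $S$. The following are equivalent.
\begin{enumerate}
\item $X$ is a limit of closed Riemannian $n$-manifolds with
$\sec\ge\kappa-o(1)$.
\item Every $p\in S$ has a neighborhood isometric to an open subset of a
smoothable space.
\end{enumerate}
If the spaces of directions $\Sigma_p$, $p\in S$, are closed Riemannian manifolds,
then these conditions are also equivalent to
\begin{enumerate}
\item[(3)] the tangent cone $T_pX$ is smoothable for every $p\in S$.
\end{enumerate}
\end{theorem}

No smoothness or rate is assumed for the convergence of $X$ to its tangent cones.
Kapovitch \cite{Kap1} proved that the spaces of directions of a smoothable space
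are homeomorphic to spheres. The next result determines, up to scaling, which
Riemannian metrics occur on them.

\begin{theorem}\label{thm:links}
For a closed connected Riemannian manifold $(\Sigma,k)$ of dimension $n-1\ge2$,
the following are equivalent.
\begin{enumerate}
\item Some rescaling $\lambda\Sigma$ is a space of directions of a smoothable space.
\item $\Sigma$ is diffeomorphic to $S^{n-1}$, and $k$ can be joined to a round
metric through metrics of positive sectional curvature.
\item For all small $\lambda>0$ there is a complete metric with $\sec\ge0$ on $\R^n$
which agrees outside a compact set with the Euclidean cone over $\lambda\Sigma$.
\end{enumerate}
\end{theorem}

\begin{remark}
By the examples in \cite{GQTT}, two manifolds close to the same singular space
cannot in general be deformed into each other. Our method also leaves open the
intermediate case of a limit whose tangent cones are all Euclidean but whose
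metric is not smooth.
\end{remark}

All of these results rest on one estimate. The difference between the connections
of $M_i$ and $N$ need not be bounded. In a suitable identification, however, it is
dominated as a quadratic form by the negative Hessian of a $C^1$-small function.

\begin{theorem}\label{thm:key}
In the situation of Theorem \ref{thm:local}, let $\e>0$. For large $i$ there are
a diffeomorphism $f_i:V_i\to V$ moving points by less than $\e$ and a smooth
function $\varphi$ on $V$ such that $g=(f_i)_*g_i$ and $B=\nabla^g-\nabla^h$ satisfy
\begin{gather}
|g-h|\le\e,\qquad|\varphi|\le\e,\qquad|d\varphi|\le\e,\label{eq:small}\\
|B(v,v)|\le\e|v|^2-\Hess_h\varphi(v,v)\qquad(v\in TV).\label{eq:dom}
\end{gather}
\end{theorem}

With this function, the path in Theorem \ref{thm:isotopy} is explicit:
\begin{equation}\label{eq:path}
G_t=e^{2t(1-t)u}\bigl((1-t)g+th+t(1-t)\,du^2\bigr),\qquad u=A\varphi,
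\end{equation}
where $A$ depends only on $n$. Linear interpolation loses curvature quadratically
in $B$. On each two-plane, \eqref{eq:dom} bounds this loss by the curvature that
the graph of $u$ gains from the Gauss equation.

Section \ref{sec:prelim} collects the known facts that we use. In Section
\ref{sec:lift} we lift smooth functions with almost sharp upper Hessian bounds and
prove Theorem \ref{thm:key}. Theorems \ref{thm:local}--\ref{thm:whe} are proved in
Section \ref{sec:deform}, and Theorems \ref{thm:smoothing} and \ref{thm:links} in
Section \ref{sec:smooth}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{BGP}, \cite{Pet2} for Alexandrov geometry. We write $d_p$ for the
distance function from $p$.

\subsection{Semiconcave functions}
For a locally Lipschitz function $w$, the inequality $\Hess w\le\Lambda$ means that
$w(\gamma(t))-\Lambda t^2/2$ is concave along every unit speed geodesic $\gamma$.
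On a Riemannian manifold, the convolution of Greene and Wu \cite{GWu} approximates
such a function uniformly on compact sets by smooth functions with Hessian
$<\Lambda+\e$. It increases the Lipschitz constant and the support by arbitrarily
little. If $\Lambda<0$, then $w$ can also be approximated in the fine $C^0$ topology
by smooth concave functions, with almost the same local Lipschitz constants.

We use the following form of Perelman's construction (\cite{Per2},
\cite[Lemma 4.2]{Kap1}, \cite[\S7.1]{Pet2}). Near any point $p$ of an Alexandrov
space there is a Lipschitz, strictly concave function $\beta$ with
\begin{equation}\label{eq:perelman}
|\beta+d_p|\le d_p/20 .
\end{equation}

The \emph{regularized minimum} $m_\eta(t_1,\dots,t_r)$ is obtained by convolving
$\min_j t_j$ in each variable with an even mollifier supported in $(-\eta,\eta)$. It
is smooth, concave and nondecreasing, and differs from the minimum by at most
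$\eta$. Its partial derivatives have sum one. A variable which exceeds another one
by $2\eta$ can be omitted. For $w=m_\eta(w_1,\dots,w_r)$ we therefore have
\begin{equation}\label{eq:min}
dw=\sum\alpha_j\,dw_j,\qquad \Hess w\le\sum\alpha_j\Hess w_j,
\qquad\alpha_j\ge0,\quad\sum\alpha_j=1 .
\end{equation}

\subsection{Curvature formulas}
Fix linearly independent tangent vectors $e_1,e_2$ at a point. For a metric $G$ and a
symmetric bilinear form $T$, put
\[
R_G=G(R(e_1,e_2)e_2,e_1),\quad\det T=T_{11}T_{22}-T_{12}^2,\quad\tr T=T_{11}+T_{22}.
\]
The sectional curvature of their span is $R_G/\det G$. In coordinates with
$\partial_1=e_1$ and $\partial_2=e_2$ at the point,
\begin{equation}\label{eq:coord}
R_G=L(G)+G^{kl}\bigl(\Gamma_{12,k}\Gamma_{12,l}-\Gamma_{11,k}\Gamma_{22,l}\bigr).
\end{equation}
Here $L(G)=\partial_1\partial_2G_{12}-\frac12\partial_1^2G_{22}-\frac12\partial_2^2G_{11}$,
and the $\Gamma_{ab,k}$ are the Christoffel symbols of the first kind. Both are
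linear in $G$.

The Gauss equation for the graph of a function $u$ reads
\begin{equation}\label{eq:graph}
R_{G+du^2}=R_G+\frac{\det\Hess_Gu}{1+|du|_G^2}.
\end{equation}
We also need its version for radial graphs. If $s\ge0$ and
$\hat G=e^{2su}(G+s\,du^2)$, then
\begin{equation}\label{eq:radial}
e^{-2su}R_{\hat G}=R_G+s\left(\frac{\det(G+s\,du^2-\Hess_Gu)}{1+s|du|_G^2}-\det G\right).
\end{equation}
Indeed, for $s=1$, the metric $\hat G$ is induced on the hypersurface $r=e^u$ of the
cone $dr^2+r^2G$. The ambient curvature term is $r^2(R_G-\det G)$, and the second
fundamental form is $r(G+du^2-\Hess_Gu)/\sqrt{1+|du|_G^2}$. For general $s>0$, apply
this case to $sG$ and $su$.

\section{Lifts of smooth functions}\label{sec:lift}

Let $M_i\to X$ and $(N,h)$ be as in Theorem \ref{thm:local}. The proofs of Theorems
\ref{thm:key} and \ref{thm:local} work equally well if the $M_i$ are $n$-dimensional
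Alexandrov spaces of curvature $\ge\kappa-o(1)$ which, for large $i$, are Riemannian
near each compact subset of $N$. We use this once in Section \ref{sec:smooth}. A
function on $M_i$ is said to be defined \emph{near} a set $A\subset N$ if it is defined
at all points within a fixed positive distance of $A$.

Lifting through distance functions goes back to Perelman; compare
\cite[Lemma 5.1]{MY}. Lifts of concave functions were used to study the convergence
of curvature tensors in \cite{Pet1}, \cite{LP}, and the next two lemmas are in that
spirit. The patching by regularized minima is Richberg's method \cite{Ri}.

\subsection{Lifts with almost sharp Hessian bounds}

\begin{lemma}\label{lem:C1}
If $x_i\in M_i$ converge to $x\in N$, there are linear isometries
$I_i:T_{x_i}M_i\to T_xN$ with the following property. Whenever smooth functions $w_i$
defined near $x$ have a common upper Hessian bound and converge uniformly to a smooth
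function $w$, we have $|(dw_i)_{x_i}-I_i^*dw|\to0$.
\end{lemma}

\begin{proof}
Take an orthonormal basis $e_1,\dots,e_n$ of $T_xN$ and a small $\ell>0$. Join $x_i$ by
minimal geodesics to points converging to $\exp_x(\pm\ell e_k)$, and let
$e_{k,i}^\pm$ be the initial unit vectors. By lower semicontinuity of angles,
$\angle(e_{k,i}^+,e_{k,i}^-)\to\pi$, and all the other angles have lower limit at least
$\pi/2$. Hence there are isometries $I_i$ with $I_ie_{k,i}^\pm\to\pm e_k$.

If $\Hess w_i\le\Lambda$, then for $0<t<\ell$,
\[
\liminf_i dw_i(e_{k,i}^\pm)\ge\frac{w(\exp_x(\pm te_k))-w(x)}{t}-\frac{\Lambda t}{2}.
\]
Letting $t\to0$ gives $\liminf_i dw_i(e_{k,i}^\pm)\ge\pm dw(e_k)$. The covectors $dw_i$
are bounded, since otherwise a normalized limit would be nonnegative on every $\pm e_k$.
The same inequalities now show that each limit of $dw_i\circ I_i^{-1}$ equals $dw$.
\end{proof}

\begin{lemma}\label{lem:lift}
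Let $\psi\in C^\infty(N)$, let $A\subset N$ be compact, and let $\e>0$. There are smooth
functions $\psi_i$ on $M_i$, defined near $A$, such that for every sequence $x_i\to x\in A$
and all large $i$, at $x_i$,
\[
|\psi_i-\psi(x)|<\e,\qquad|d\psi_i-I_i^*d\psi|<\e,\qquad
\Hess\psi_i<I_i^*\Hess\psi+\e g_i .
\]
\end{lemma}

\begin{proof}
Put $a=1+\max_A|d\psi|$, and let $\ell>0$ be small. In this proof $C$ is independent of
$\ell$ and $i$.

Given $x_0\in A$ and an orthonormal basis $e_k$ at $x_0$, put
$p_k=\exp_{x_0}(-\ell e_k)$, $q_k=\exp_{x_0}(\ell e_k)$, and
\[
y_k=d_{p_k}^2/2\ell,\qquad z_k=d_{q_k}^2/2\ell .
\]
Near $x_0$ these functions are smooth, with Hessian at least $\ell^{-1}-C\ell$. Lift
$p_k,q_k$ to $M_i$ and smooth the corresponding functions there. By Hessian comparison,
we obtain smooth $y_{k,i}\to y_k$ and $z_{k,i}\to z_k$ with Hessian less than
$\ell^{-1}+C\ell$.

At $x_0$ we have $\nabla y_k=e_k=-\nabla z_k$. Thus $y=(y_k)$ is a coordinate system near
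$x_0$. Write $\psi=F(y)$ and $z_k=Z_k(y)$, and define
\[
\Psi(y,z)=F(y)+a\sum_k\bigl(z_k-Z_k(y)\bigr).
\]
At $x_0$, we have $\partial\Psi/\partial y_k=d\psi(e_k)+a$ and
$\partial\Psi/\partial z_k=a$. On a small closed neighborhood, all first derivatives of
$\Psi$ therefore lie in $(0,3a)$.

Let $\theta=\theta(y)$ take values in $[0,1]$, vanish near $x_0$, and equal one near the
boundary of this neighborhood. For small $\eta>0$, the first derivatives of
$\Psi+4\eta\theta$ still lie in $(0,3a)$. The functions
\[
w_i=\Psi(y_i,z_i)+4\eta\,\theta(y_i)
\]
converge uniformly to $w=\psi+4\eta\theta$. The chain rule and Lemma \ref{lem:C1} give
\[
dw_i=I_i^*dw+o(1),\qquad\Hess w_i\le I_i^*\Hess w+(C\ell+o(1))g_i .
\]

Choose finitely many such data, indexed by $j$, so that the interiors of the sets
$\{\theta_j=0\}$ cover $A$. Use the same $\eta$ for all of them. Near $A$, and near the
boundary of its domain, each $w_{j,i}$ exceeds another $w_{l,i}$ by more than $2\eta$ for
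large $i$. Hence the regularized minimum $m_\eta$ of those $w_{j,i}$ which are defined at a
given point is a smooth function $\psi_i$ near $A$. By \eqref{eq:min}, it has the required
properties if we take first $\ell$ and then $\eta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
Choose $r>0$ so that the closed $10r$-neighborhood $A$ of $V$ is a compact subset of $N$ on
which the injectivity radius exceeds $10r$. Fix a smooth embedding
$\Phi=(\Phi^1,\dots,\Phi^m):N\to\R^m$ and a smooth map $\pi$ from a tubular neighborhood to
$N$ with $\pi\circ\Phi=\mathrm{id}$. Below, $C$ and the constants in $O(\e)$ are independent of
$\e$ and $i$. It suffices to prove the theorem with $C\e$ in place of $\e$.

Let $\Phi_i^a$ and $\bar\Phi_i^a$ be the lifts of $\Phi^a$ and $-\Phi^a$ given by Lemma
\ref{lem:lift}. Define
\[
f_i=\pi\circ\Phi_i,\qquad\phi_i=\sum_a(\Phi_i^a+\bar\Phi_i^a).
\]
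We verify the estimates along an arbitrary sequence $x_i\to x\in A$. By compactness, they
then hold uniformly for large $i$.

Lemma \ref{lem:lift} shows that $f_i$ moves points by $O(\e)$, that
$|f_i^*h-g_i|=O(\e)$, and that $|\phi_i|+|d\phi_i|=O(\e)$. Put
$E^a=\Hess\Phi_i^a-I_i^*\Hess\Phi^a$. Then
\[
E^a\le\e g_i,\qquad\Hess(\Phi_i^a+\bar\Phi_i^a)\le E^a+\e g_i .
\]
For a unit vector $v$, it follows that
\begin{equation}\label{eq:E}
|E^a(v,v)|\le2\e-E^a(v,v)\le3\e-\Hess(\Phi_i^a+\bar\Phi_i^a)(v,v).
\end{equation}
The second fundamental form of the map $f_i$ is
\[
\nabla df_i(v,v)=d\pi\bigl(\Hess\Phi_i(v,v)\bigr)+\nabla d\pi(d\Phi_iv,d\Phi_iv).
\]
The same expression formed with $\Phi$, $x$ and $I_iv$ vanishes, because
$\pi\circ\Phi=\mathrm{id}$. Subtracting, we get $\nabla df_i(v,v)=d\pi(E(v,v))+O(\e)$. By
\eqref{eq:E}, there is a constant $C_1$ such that
\begin{equation}\label{eq:ddf}
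|\nabla df_i(v,v)|\le C\e-C_1\Hess_{g_i}\phi_i(v,v).
\end{equation}

Next we show that $f_i$ maps $V_i=f_i^{-1}(V)$ bijectively to $V$. Let $x\in M_i$ lie within
distance $r$ of $V$. Since $df_i$ is almost isometric, radial geodesics of length less than
$4r$ from $f_i(x)$ lift uniquely to curves from $x$. This gives a section of $f_i$ over
$B(f_i(x),4r)$. By uniqueness of path lifting, its image contains $B(x,3r)$. Thus $f_i$ is
injective on $B(x,3r)$, and its image contains $B(f_i(x),4r)$. Since $f_i$ moves points by
$O(\e)\ll r$, the claim follows.

Identify $V_i$ with $V$ by $f_i$. Then $\nabla df_i=-B$ and
$\Hess_g\phi_i=\Hess_h\phi_i-d\phi_i(B)$. For small $\e$ we have $C_1|d\phi_i|\le1/2$, so the
last term can be absorbed in the left side of \eqref{eq:ddf}. The function
$\varphi=2C_1\phi_i$ has the required properties. \qed

\begin{remark}\label{rem:family}
Suppose that $N=X$ is closed, and fix $\e$. The only choices above that depend on $M_i$ are
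the smoothed functions $y_{k,i}$, $z_{k,i}$. The pair $(f_i,\phi_i)$ is obtained from them by
fixed smooth formulas. Arguing by contradiction, we find $\delta>0$ such that the conclusion
holds for every metric $g$ on $N$ with $\sec\ge\kappa$ and $|g-h|<\delta$, and for every choice
of smoothings that are $\delta$-close to $d_g(p_k,\cdot)^2/2\ell$ and $d_g(q_k,\cdot)^2/2\ell$
and have $g$-Hessian less than $\ell^{-1}+C\ell$.

These conditions are convex in the smoothing and $C^\infty$-open in $g$. If $g$ varies in a
compact $C^\infty$-continuous family, a partition of unity on the parameter space therefore
makes the smoothings, and hence $f$ and $\varphi$, vary $C^\infty$-continuously.
\end{remark}

\section{Deformation of metrics}\label{sec:deform}

In this section $e_1,e_2$ is an arbitrary $h$-orthonormal pair, and norms refer to $h$.

\subsection{The curvature lost by interpolation}

\begin{lemma}\label{lem:interp}
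Let $g,h$ be metrics with $|g-h|\le1/2$. Suppose that a symmetric form $P$ satisfies
$|(\nabla^g-\nabla^h)(v,v)|\le P(v,v)$ for all $v$. For a smooth function $\chi$ with values
in $[0,1]$, put $g_\chi=(1-\chi)g+\chi h$. Then, with $C=C(n)$,
\begin{align*}
R_{g_\chi}\ge{}&(1-\chi)R_g+\chi R_h-C\chi(1-\chi)\det P-C|d\chi|\tr P\\
&-C|g-h|\bigl(|\Hess_h\chi|+|d\chi|^2\bigr),
\end{align*}
and
\[
|(\nabla^{g_\chi}-\nabla^h)(v,v)|\le C\bigl(P(v,v)+|d\chi|\,|g-h|\,|v|^2\bigr).
\]
\end{lemma}

\begin{proof}
Use normal coordinates of $h$ at the given point, with $\partial_1=e_1$ and $\partial_2=e_2$. At
this point the symbols of $h$ vanish. The symbols $\Gamma_{ab,k}$ of $g$ satisfy
$|\Gamma_{ab,k}v^av^b|\le2P(v,v)$. Those of $g_\chi$ are $(1-\chi)\Gamma_{ab,k}+D_{ab,k}$, where
$|D|\le C|d\chi|\,|g-h|$. This proves the second assertion.

Now restrict $a,b,c$ to $\{1,2\}$, while $k,l$ remain arbitrary. By polarization,
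\[
|\Gamma_{ab,k}|\le C\tr P,\qquad
|\partial_ag_{bc}|=|\Gamma_{ab,c}+\Gamma_{ac,b}|\le C\tr P .
\]
Moreover,
\begin{equation}\label{eq:mixed}
|\Gamma_{11,k}\Gamma_{22,l}+\Gamma_{22,k}\Gamma_{11,l}-2\Gamma_{12,k}\Gamma_{12,l}|\le C\det P .
\end{equation}
Indeed, both sides are multiplied by the same factor under a change of basis of the plane.
If $P$ is definite on the plane, we may thus assume that it is the identity there, and then
\eqref{eq:mixed} is clear. The semidefinite case follows by approximation.

The product rule gives
\[
|L(g_\chi)-(1-\chi)L(g)-\chi L(h)|\le C|d\chi|\tr P+C|g-h|\,|\Hess_h\chi| .
\]
Expand $R_{g_\chi}-(1-\chi)R_g-\chi R_h$ by \eqref{eq:coord}. The terms containing $D$ are
bounded by $C|D|\tr P+C|D|^2$. The remaining quadratic term is
\[
(1-\chi)\bigl((1-\chi)g_\chi^{kl}-g^{kl}\bigr)
\bigl(\Gamma_{12,k}\Gamma_{12,l}-\Gamma_{11,k}\Gamma_{22,l}\bigr).
\]
Its coefficient is symmetric in $k,l$ and is $O(\chi(1-\chi))$. Hence \eqref{eq:mixed}
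completes the proof.
\end{proof}

In the next two proofs we identify the manifolds by the map of Theorem \ref{thm:key} and put
\[
P=\e h-\Hess_h\varphi\ge0 .
\]
Lemma \ref{lem:interp} applies to this form, and $C$ denotes its constant. We have no upper
bound for $P$ or for $R_g$, and none will be used.

\subsection{Proofs of Theorems \ref{thm:isotopy} and \ref{thm:local}}

\begin{proof}[Proof of Theorem \ref{thm:isotopy}]
By Theorem \ref{thm:key} with $V=N$, we may assume \eqref{eq:small} and \eqref{eq:dom} with
$\e$ as small as we wish. Put $A=\sqrt{8C}$, $u=A\varphi$, $s=t(1-t)$ and $g_t=(1-t)g+th$, and
define $G_t$ by \eqref{eq:path}. Below, $C'$ depends only on $n$ and $\kappa$.

By the second assertion of Lemma \ref{lem:interp},
\[
\Hess_{g_t}u\le A(\e h-P+C\e P)\le A\e h-\tfrac A2P .
\]
Hence $T=g_t+s\,du^2-\Hess_{g_t}u$ satisfies $T\ge(1-C'\e)h+\frac A2P$. It follows that
\[
\frac{\det T}{1+s|du|_{g_t}^2}-\det g_t\ge\frac{A^2}{8}\det P-C'\e=C\det P-C'\e .
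\]
In \eqref{eq:radial}, this gain cancels the loss in Lemma \ref{lem:interp}, and we get
\[
e^{-2su}R_{G_t}\ge(1-t)R_g+tR_h-C's\e .
\]
Since $\det g_t=(1-t)\det g+t-s\det(g-h)$, we also have
\[
e^{-2su}\det G_t=(1-t)\det g+t+O(s\e).
\]
Let $\mu=\min\sec h-\kappa>0$. As $R_g\ge\kappa\det g$, we conclude that
\[
e^{-2su}(R_{G_t}-\kappa\det G_t)\ge t\mu-C's\e\ge t\mu/2
\]
for small $\e$. This proves the theorem. Note also that $|G_t-h|\le C'\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose smooth functions $\chi_0,\omega_0,\omega_1:V\to[0,1]$ with compact support such that
\begin{itemize}
\item $\chi_0=1$ near $K$, and $\omega_0=1$ on the support of $\chi_0$;
\item $\omega_1=0$ near $K$, and $\omega_1=1$ on the closure of $\{0<\chi_0<1\}$.
\end{itemize}
Let the pair $(\chi,\omega)$ run linearly through
\[
(0,0)\to(0,\omega_0)\to(\chi_0,\omega_0)\to(\chi_0,\omega_1),
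\]
with a smooth reparametrization at the corners. At every stage, near each point where
$\omega\ne1$, the function $\chi$ is identically $0$ or identically $1$.

Fix a smooth concave nondecreasing function $F$ with $F=0$ on $[-1/4,\infty)$ and $F'=1$ on
$(-\infty,-1/2]$. Put $A=1+8C(1+\max|d\chi_0|)$. Given a small $\eta>0$, apply Theorem
\ref{thm:key} with $\e<\eta/4A$, and define
\[
u=\eta F(A\varphi/\eta-\omega),\qquad G=e^{2u}(g_\chi+du^2).
\]
We have $u=0$ where $\omega=0$, and $F'=1$ where $\omega=1$. Thus $G$ starts at $g$, equals $g$
outside a compact subset of $V$, and finally equals $h$ near $K$. Let $C'$ denote constants
independent of $\eta$, $\e$ and $i$. Then $|u|+|du|+|G-h|\le C'\eta$.

For small $\eta$, the concavity of $F$ and the second assertion of Lemma \ref{lem:interp} give
\[
\Hess_{g_\chi}u\le F'\Hess_{g_\chi}(A\varphi-\eta\omega)\le C'\eta h-\tfrac A2F'P .
\]
By \eqref{eq:radial} with $s=1$,
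\[
e^{-2u}R_G\ge R_{g_\chi}+\tfrac A8F'\tr P+\tfrac{A^2}{8}(F')^2\det P-C'\eta .
\]
Where $\omega=1$, the terms containing $P$ dominate the corresponding losses in Lemma
\ref{lem:interp}. Elsewhere those losses vanish. Hence
\[
e^{-2u}R_G\ge(1-\chi)R_g+\chi R_h-C'\eta
\]
everywhere. Since $\sec h\ge\kappa$, we have $\sec G\ge\kappa-C'\eta$ for large $i$. It remains
to let $\eta$ tend to zero slowly as $i\to\infty$.
\end{proof}

\subsection{Families of metrics}
We may assume that $N$ is connected. Fix a $C^0$ norm $\|\cdot\|$, and put
$\mathcal U(h,\e)=\{g\in\mathcal R_\kappa(N):\|g-h\|<\e\}$.

\begin{lemma}\label{lem:LC}
For $h\in\mathcal R_\kappa(N)$ and $\e>0$ there is $\delta>0$ such that, in the $C^\infty$
topology, every continuous map from a sphere to $\mathcal U(h,\delta)$ is null-homotopic in
$\mathcal U(h,\e)$.
\end{lemma}

\begin{proof}
By Remark \ref{rem:family}, the paths \eqref{eq:path} deform the family $g_z$ continuously to a
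family $f_z^*h$, inside $\mathcal U(h,\e)$ if $\delta$ is small. Here the $f_z$ are
$(1+\delta')$-bi-Lipschitz diffeomorphisms which are $\delta'$-close to the identity, and
$\delta'\to0$ as $\delta\to0$.

We deform them to the identity by mollification, in the manner of Shikata \cite{Sh}. Let $\Phi$
be an isometric embedding of $(N,h)$ in $\R^m$ and $\pi$ the nearest point projection. Let $\rho$
be a radial mollifier supported in the unit ball, and put
\[
f^r(x)=\pi\Bigl(\int_{T_xN}\Phi\bigl(f(\exp_xrv)\bigr)\rho(v)\,dv\Bigr),\qquad r\ge0 .
\]
This is $C^\infty$-continuous in $(f,r)$, and $f^0=f$.

We claim that $(f^r)^*h\to h$ uniformly as $(\delta',r)\to(0,0)$. This is clear for $r=0$. For
$r>0$, rescale by $1/r$ about any sequence of points. A subsequence of the maps $\Phi\circ f$
converges locally uniformly to an affine isometric map. The averaging kernels converge smoothly
to $\rho$. Hence the averages converge in $C^1$ to the same affine map, which proves the claim.

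Thus there is $r_0>0$ such that, for small $\delta'$ and all $r\le r_0$, the map $f^r$ is a local
diffeomorphism with $(f^r)^*h\in\mathcal U(h,\e)$. It is a diffeomorphism, since it is homotopic to
$f$. Take $r_0$ so small that $\mathrm{id}^{r_0}$ is $C^1$-close to the identity. With $r_0$ fixed,
$f^{r_0}\to\mathrm{id}^{r_0}$ in $C^1$ as $\delta'\to0$. The homotopy
$\pi((1-t)\Phi\circ f^{r_0}+t\Phi)$ now completes the deformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whe}]
Let $F:D^k\to\mathcal R_\kappa(N)$ be $C^0$-continuous, and $C^\infty$-continuous on
$\partial D^k$. It suffices to deform $F$, relative to the boundary, to a $C^\infty$-continuous map.

By compactness, Lemma \ref{lem:LC} holds for all $h\in F(D^k)$ with one nondecreasing function
$\delta(\e)\le\e$. Put $\e_{k+1}(t)=t$ and $\e_j(t)=\frac12\delta(\frac12\e_{j+1}(t))$. Regard $F$
as a map on $Y=D^k\times(0,1]$. Triangulate $Y$ locally finitely, so finely that the oscillation of
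$F$ on each simplex $\sigma$ is less than $\e_0(t_\sigma)$. Here $t_\sigma$ is the minimum of the
second coordinate on the union of the simplices containing $\sigma$. Note that $t_\tau\le t_\sigma$
when $\tau$ is a face of $\sigma$.

Set $H=F$ on the vertices and on $\partial D^k\times(0,1]$. By Lemma \ref{lem:LC} and induction on
$j$, the map $H$ extends $C^\infty$-continuously over each $j$-simplex $\sigma$ with
$\|H-F\|\le\e_j(t_\sigma)$ there. In particular, $\|H(z,t)-F(z)\|\le t$. Setting $H(z,0)=F(z)$ gives
the required $C^0$-continuous homotopy.
\end{proof}

\section{Smoothing of isolated singularities}\label{sec:smooth}

\subsection{Raising the curvature near a point}
The first lemma is a version of the averaging construction in \cite{Per2}, \cite{Kap1}.

\begin{lemma}\label{lem:bump}
For $v>0$ there are $L=L(n,v)\ge1$ and $r_0=r_0(n,v)\in(0,1)$ with the following property. If $M^n$
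is complete, $\sec\ge-1$ and $\vol B(p,1)\ge v$, then there is a smooth function $b$ supported in
$B(p,1)$ with
\[
|b|,\ |db|\le L,\qquad\Hess b\le L,\qquad\Hess b\le-1\ \text{ on }B(p,r_0).
\]
\end{lemma}

\begin{proof}
All constants depend only on $n$ and $v$. Choose $a>0$ so that $A=B(p,1)\setminus B(p,2a)$ has
volume at least $v/2$. Let $\xi$ be a unit vector at $x\in B(p,a)$. By Bishop's inequality in polar
coordinates at $x$, the set of $q\in A$ with $|\langle\nabla d_q,\xi\rangle|<\tau$ has volume at most
$C\tau$. Hence $\int_A\langle\nabla d_q,\xi\rangle^2\,dq\ge c>0$.

Put $\psi_q=d_q-d_q(p)$ and $w=\int_A(\psi_q-\Lambda\psi_q^2)\,dq$. On $B(p,r_1)$, where
$r_1=\min\{a,1/(4\Lambda)\}$, we have $1/2\le1-2\Lambda\psi_q\le3/2$. Hessian comparison gives
$\Hess w\le C-2\Lambda c$ there. Choose $\Lambda$ so that this is at most $-2$.

Take a smooth nondecreasing function $F$ which equals $-\sup|w|-1$ on $[0,r_1/3]$ and $\sup|w|+1$ on
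$[2r_1/3,\infty)$. The function $\min\{w+F(d_p),0\}$, extended by zero, is uniformly Lipschitz and
uniformly semiconcave. It has Hessian at most $-2$ on $B(p,r_1/3)$. Smooth it, and put $r_0=r_1/4$.
\end{proof}

\begin{lemma}\label{lem:raise}
For $v,\Lambda>0$ and $0<\e<1$ there is $r>0$ such that, for every $(M,p)$ as in Lemma
\ref{lem:bump}, there is a smooth function $u$ supported in $B(p,\e)$ with
\[
|u|,\ |du|\le\e,\qquad\Hess u\le\e,\qquad\Hess u\le-\Lambda\ \text{ on }B(p,r).
\]
\end{lemma}

\begin{proof}
By relative volume comparison, Lemma \ref{lem:bump} applies with common constants $L,r_0$ to
$\rho^{-1}M$ for all $\rho\le1$. Multiplying the resulting function by $\rho^2$, we obtain $b_\rho$
supported in $B(p,\rho)$. It has $C^1$ norm $O(\rho)$, Hessian at most $L$, and Hessian at most $-1$
on $B(p,r_0\rho)$.

Put $\rho_j=r_0^j\rho$, $a_0=\e/L$ and $a_j=(a_0+\dots+a_{j-1})/L$, and let
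$u=\sum_{j=0}^Ja_jb_{\rho_j}$. Outside $B(p,\rho_1)$ we have $\Hess u\le\e$. On
$B(p,\rho_j)\setminus B(p,\rho_{j+1})$, for $1\le j\le J$,
\[
\Hess u\le La_j-(a_0+\dots+a_{j-1})=0 .
\]
On $B(p,\rho_{J+1})$ we have $\Hess u\le-a_0(1+1/L)^J$. Take first $J$ large and then $\rho$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smoothing}}
Clearly (1) implies (2). It implies (3) by a diagonal argument.

\emph{(2) implies (1).} Let $r>0$ be small. For each $p\in S$, apply Theorem \ref{thm:local} to a
smoothing of a neighborhood of $p$, with $K=\{r/4\le d_p\le3r/4\}$. The deformed manifolds contain an
isometric copy of $K$. Since $f_i$ is defined at all points near $K$ and moves them by $o(1)$, this
copy encloses a compact region approximating $B(p,r/4)$. Glue these regions into $X$ along the annuli.

We obtain closed manifolds $M_i\to X$ with $\sec\ge\kappa$ outside the balls $B(p_i,r)$, where
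$p_i\to p\in S$. For large $i$, they have a lower curvature bound and a lower bound for the volumes of
unit balls, both independent of $r$. After scaling, we may assume that $\sec\ge-1$.

Given a small $\e>0$, choose $r$ by Lemma \ref{lem:raise} with $\Lambda=|\kappa|+1$. Let $u$ be the sum
of the functions which that lemma attaches to the points $p_i$. Their supports are disjoint. On every
plane $\sigma$, the conformal change formula gives
\[
\sec_{e^{2u}g_i}(\sigma)\ge e^{-2u}\bigl(\sec_{g_i}(\sigma)-\tr_\sigma\Hess u-|du|^2\bigr)
\ge\kappa-O(\e).
\]
Letting $i\to\infty$ and $\e\to0$ proves (1).

\emph{(3) implies (2).} We perform the following operation at every $p\in S$. Let $r$ be the radial
function of the cone $T_pX$, which is Riemannian away from its vertex. Let $\rho_j\to0$, so that
$X_j=(\rho_j^{-1}X,p)$ converges to $T_pX$. By scaling a smoothing of the cone, we find complete
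manifolds $Y_j\to T_pX$ with $\sec\ge-\rho_j^2$.

Apply Theorem \ref{thm:local} to both sequences, with $V=\{4<r<6\}$ and $K=\{4.5\le r\le5.5\}$. Glue
the inner part of $Y_j$ to the outer part of $X_j$. The resulting spaces $Z_j$ converge to $T_pX$. They
have curvature $\ge-o(1)$ over $V$ and $\ge-C\rho_j^2$ elsewhere. We must remove the loss over $V$
before scaling back.

Take $\beta$ as in \eqref{eq:perelman} and smooth it away from $p$, keeping it Lipschitz and concave,
with $|\beta+d_p|\le d_p/10$. On the cone, $\Hess(-r^2)=-2$. By Lemma \ref{lem:lift}, the function $-r^2$
has uniformly Lipschitz lifts $q_j$ to $Z_j$ over $\{1\le r\le10\}$, as close to it as we wish, with
$\Hess q_j\le-1$. Put
\[
u_j=m_1\bigl(-4,\ q_j,\ 200(\beta/\rho_j+7.5)\bigr),
\]
where the third entry is omitted over $\{r\le6.5\}$. Near $r=6.5$ that entry is positive, so $u_j$ is
smooth. It equals $-4$ near $r=1$, equals $q_j$ over $\{3\le r\le6.5\}$, and equals the third entry
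over $\{r\ge9\}$. Hence it extends to a smooth concave function, constant in the inner region and given
by the third entry in the outer one.

Add $\e^2du_j^2$ to the metric. By \eqref{eq:graph}, for fixed small $\e$ and large $j$, the curvature
becomes positive over $V$ and stays $\ge-C\rho_j^2$ elsewhere. After scaling back, it is $\ge-C$. In
the outer region, the added tensor is then $(200\e)^2d\beta^2$, independently of $j$. Cut it off on a
fixed annulus about $p$. This changes the curvature by $O(\e^2)$.

As $j\to\infty$ and $\e\to0$, the closed manifolds so obtained converge to $X$ with a common lower
curvature bound. Thus $X$ is smoothable, and (2) holds. \qed

\subsection{Proof of Theorem \ref{thm:links}}
Blowing down shows that (3) implies (1).

\emph{(1) implies (2).} We combine Theorem \ref{thm:local} with Kapovitch's use of convex level sets
\cite{Kap1}. The cone over $\lambda\Sigma$ is a limit of complete manifolds $(M_i,p_i)$ with
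$\sec\ge-o(1)$. By Theorem \ref{thm:local} and a diagonal argument, we may assume that $M_i$ is isometric
to the cone over $\{\rho_i\le r\le1\}$, where $\rho_i\to0$.

Take $b$ and $r_0$ from Lemma \ref{lem:bump}. For a large constant $\Lambda$ independent of $i$, the
function
\[
w=m_1\bigl(b,\ \Lambda(r_0^2/4-r^2)\bigr)
\]
equals $b$ near $r=r_0/4$ and equals its second entry near $r=3r_0/4$. Extend it by $b$ to the compact
connected domain $D_i$ bounded by $\{r=3r_0/4\}$. Then $\Hess w\le-1$ and $|dw|\le C$ on $D_i$.

The boundary of $D_i$ is a regular level set, along which the gradient points inward. All critical points
are nondegenerate maxima. Since $D_i$ is connected, there is exactly one. By the Gauss equation, every
regular level set has $\sec\ge C^{-2}-o(1)>0$.

Fix a large $i$. The gradient flow identifies these level sets. This gives a path of positively curved
metrics from a multiple of $k$ to the metric of a level set near the maximum. After rescaling, such level
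sets converge smoothly to an ellipsoid in $\R^n$. Ellipsoids deform through ellipsoids to a round sphere,
which proves (2).

\emph{(2) implies (3).} This is the familiar construction of a neck with slowly varying cross-sections.
Let $k_t$, $t\in\R$, be a smooth family of positively curved metrics, equal to a unit round metric for
$t\le1$ and to $k$ for $t\ge2$. For small $\theta>0$, consider
\[
G=a(r)^2dr^2+r^2k_{\theta\log r},\qquad a(r)=\sqrt{1+r^2}.
\]
For $r\le e^{1/\theta}$ this is a paraboloid. For larger $r$, the shape operator of a level set is
$(ar)^{-1}(\mathrm{Id}+\theta E_{\theta\log r})$, where $E_t=\frac12k_t^{-1}\dot k_t$.

Every two-plane has an orthonormal basis $\xi$, $\nu\cos\alpha+\zeta\sin\alpha$, where $\nu$ is the unit
normal and $\xi,\zeta$ are tangent to the level set. The Riccati, Codazzi and Gauss equations bound its
curvature from below by
\[
\frac{ra'/a-C\theta}{a^2r^2}\cos^2\alpha-\frac{C\theta}{ar^2}|\cos\alpha\sin\alpha|
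+\frac{c-Ca^{-2}}{r^2}\sin^2\alpha ,
\]
with $c,C>0$ depending only on the family $k_t$. Since $ra'/a\ge1/2$, this is positive for small $\theta$.

Let $r_1=e^{3/\theta}$. For any $\lambda<1/a(2r_1)$, modify $a$ on $[r_1,\infty)$ so that it is smooth,
nondecreasing and eventually equal to $1/\lambda$. In this region the curvature is a convex combination
of the radial value $a'/(a^3r)\ge0$ and the tangential values $(\sec k-a^{-2})/r^2>0$. Outside a compact
set, the metric is that of the cone over $\lambda\Sigma$. \qed

\end{document}
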